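\documentclass[a4paper]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\Types}{\mathcal{D}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Cube sums and perfect powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $x^3+y^3=z^p$ has no solution in nonzero coprime integers for a set of primes $p$ of density one. The best density previously known was about $0.844$. More precisely, the exceptional exponents up to $Y$, prime or not, number $O(Y/(\log Y)^A)$ for every $A$. The same holds for $x^3+y^3=nz^p$ whenever $n$ is not a sum of two coprime integer cubes. The proof uses a bilinear estimate from a recent preprint of OpenAI.
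\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 1$ and $m\geq 3$ be integers. A solution $(a,b,c)\in\BZ^3$ of
\begin{equation}\label{eq:main}
x^3+y^3=nz^m
\end{equation}
is \emph{primitive} if $\gcd(a,b)=1$ and $c\neq 0$, and \emph{nontrivial} if moreover $ab\neq0$. The case $m=3$ is the classical problem of rational cube sums. Shu and Yin \cite{SY} used Heegner points to find solutions for $n=3q$ and $n=3q^2$, where $q\equiv 2,5\pmod 9$ is prime. Since then Sylvester's conjecture has been proved by Yin and by Burungale and Tian (see \cite{BT}), and the full BSD formula has been announced in Selmer corank at most one \cite{OABSD}. We make no progress on the curves of higher corank. We consider instead the other classical question on sums of two cubes: can a sum of two coprime cubes be a higher power?

It is conjectured that \eqref{eq:main} has no nontrivial solution when $n=1$. This is Beal's conjecture in signature $(3,3,m)$. Our main result proves it for almost all prime exponents.

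\begin{thm}\label{main}
For every $A>0$, the number of integers $3\leq m\leq Y$ for which
\[x^3+y^3=z^m\]
has a nontrivial solution is $O_A(Y/(\log Y)^A)$. In particular, the primes $p$ for which $x^3+y^3=z^p$ has no nontrivial solution have natural density one.
\end{thm}

The case $m=3$ is due to Euler. Bruin \cite{Bruin}, Dahmen \cite{Dahmen}, Kraus \cite{Kraus} and Chen--Siksek \cite{CS} settled a large finite range of exponents. Chen and Siksek also used quadratic reciprocity to treat a set of prime exponents of positive density, and hence a set of integers $m$ of density one. Freitas \cite{Freitas} added the primes $p\equiv2\pmod 3$ by a symplectic argument, which raised the density among the primes to about $0.844$. These results rest on congruence conditions on $p$, and they leave a positive proportion of the primes open.

The method also applies with a coefficient.

\begin{thm}\label{main2}
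Suppose that $n\geq1$ is not of the form $a_0^3+b_0^3$ with coprime integers $a_0,b_0$. Then for every $A>0$, the number of integers $3\leq m\leq Y$ for which \eqref{eq:main} has a primitive solution is $O_{n,A}(Y/(\log Y)^A)$.
\end{thm}

The hypothesis is necessary, since otherwise $(a_0,b_0,1)$ is a primitive solution for every $m$. It holds for the numbers $3q$ and $3q^2$ above, because a sum of two integer cubes is never $\pm3$ modulo $9$. For prime $n$, Bennett, Bruni and Freitas \cite{BBF} excluded all large prime exponents for most $n$, and a positive proportion of prime exponents for further values of $n$. Theorem \ref{main} is not a special case of Theorem \ref{main2}, as $1=1^3+0^3$.

The proof uses auxiliary primes $\ell=kp+1$, as Sophie Germain did. Kraus \cite{Kraus} first combined such primes with a Frey curve to test one exponent at a time, and his test was refined in \cite{CS}. We observe that no computation with the curve is needed when $\ell\equiv7\pmod{12}$ and $k$ is small. The $2$-torsion of the Frey curve then shows that $\ell\nmid c$, and factorization in $\BZ[\omega]$ shows that $\ell$ divides a nonzero integer which depends on $k$ but not on $p$. Counting the prime factors of these integers, an idea of Adleman and Heath-Brown \cite{AHB}, leaves few possibilities for $p$. It remains to find such an $\ell$ for almost all $p$, which we do in Section \ref{sec:aux}.

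Section \ref{sec:aux} rests on a theorem of Fouvry and Radziwi\l\l{} \cite{FR} and on a bilinear estimate from the preprint \cite{OA}. We state both in full and do not reprove them. To our knowledge \cite{OA} has not been refereed, and both main theorems depend on it; all other inputs are published. We do not obtain the conjecture for all exponents, nor do we show that the exceptional set is finite.

\section{Factorization over the Eisenstein integers}

Let $\omega=(-1+\sqrt{-3})/2$, $K=\BQ(\omega)$ and $\CO_K=\BZ[\omega]$, and write $\Nm$ for the norm from $K$ to $\BQ$. We fix $n\geq1$. In this section and the next, $p\geq5$ is a prime and $(a,b,c)$ is a primitive solution of \eqref{eq:main} with $m=p$.

\subsection{The type of a solution}

Let $\Types_n$ be the finite set of $\delta\in\CO_K$ which divide $3n$ and are divisible by no rational prime. For $\delta\in\Types_n$ we have $\Nm\delta\mid 3n$, and we put
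\[d_\delta=n/\Nm\delta\in\tfrac13\BZ.\]

\begin{lem}\label{descent}
There are $\delta\in\Types_n$, $\gamma\in\CO_K$ prime to $3$, and $u\in\BZ$ such that
\[a+b\omega=\delta\gamma^p,\qquad a+b=d_\delta u^p,\qquad c=u\,\Nm\gamma.\]
\end{lem}

\begin{proof}
Put $\beta=a+b\omega$. No rational prime divides $\beta$, and
\[(a+b)\Nm\beta=nc^p,\qquad \Nm\beta=(a+b)^2-3ab.\]
Let $\pi\nmid3$ be a prime of $\CO_K$ dividing $\beta$. Then $q=\Nm\pi$ is a split prime and $\ov\pi\nmid\beta$. Also $q\nmid a+b$, since $\gcd(a,b)=1$. Hence
\[v_\pi(\beta)=v_q(\Nm\beta)=v_q(n)+p\,v_q(c).\]
Let $\gamma$ be the product of $\pi^{v_q(c)}$ over these primes $\pi$, taken up to units, and put $\delta=\beta/\gamma^p$. As $\sqrt{-3}$ divides $\beta$ at most once, we have $\delta\in\Types_n$. Finally $u=c/\Nm\gamma$ is an integer, and $a+b=nc^p/\Nm\beta=d_\delta u^p$.
\end{proof}

We say that $(a,b,c)$ has \emph{type} $\delta$. We call $\delta\in\Types_n$ \emph{represented} if there is a unit $\varepsilon\in\CO_K^\times$ such that
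\[\varepsilon\delta=a_0+b_0\omega,\qquad a_0+b_0=d_\delta\qquad(a_0,b_0\in\BZ).\]
In that case $\gcd(a_0,b_0)=1$ and $a_0^3+b_0^3=d_\delta\,\Nm\delta=n$.

For all integers $a,b$ we have
\begin{equation}\label{linear}
(a+b)+\omega(a+b\omega)+\ov\omega(a+b\ov\omega)=0.
\end{equation}
So a solution of type $\delta$ satisfies the three-term equation
\begin{equation}\label{three}
d_\delta u^p+\omega\delta\gamma^p+\ov{\omega\delta}\,\ov\gamma^{\,p}=0.
\end{equation}

\subsection{Resultants}

\begin{lem}\label{roots}
Let $\delta\in\Types_n$. If $d_\delta+\omega\delta\xi+\ov{\omega\delta}\xi'=0$ for some roots of unity $\xi,\xi'\in\BC$, then $\delta$ is represented.
\end{lem}

\begin{proof}
The numbers $\rho=\omega\delta\xi$ and $\ov{\omega\delta}\xi'$ have the same absolute value, and their sum $-d_\delta$ is real and nonzero. So they are complex conjugates, and they are the roots of $T^2+d_\delta T+\Nm\delta$. Being algebraic integers, they force $d_\delta\in\BZ$.

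If $\rho\in K$, then $\xi\in\CO_K^\times$. Write $\xi\delta=a_0+b_0\omega$. By \eqref{linear} we get $a_0+b_0=-\rho-\ov\rho=d_\delta$, so $\delta$ is represented.

Suppose that $\rho\notin K$. Then $\BQ(\rho)$ is an imaginary quadratic field other than $K$, and $0<d_\delta^2<4\Nm\delta$. If $j$ is the order of $\xi$, then
\[\rho^j=(\omega\delta)^j\in K\cap\BQ(\rho)=\BQ.\]
Hence $\delta$ and $\ov\delta$ generate the same ideal. Since no rational prime divides $\delta$, this gives $\Nm\delta\in\{1,3\}$. Moreover $\rho/\ov\rho$ is a root of unity, so
\[d_\delta^2/\Nm\delta=\rho/\ov\rho+\ov\rho/\rho+2\]
is an integer. Therefore $(d_\delta,\Nm\delta)$ is $(1,1)$ or $(3,3)$. In both cases $d_\delta^2-4\Nm\delta=-3$, which contradicts $\rho\notin K$.
\end{proof}

For $k\geq1$ we define an analogue of Wendt's determinant,
\[R_k(\delta)=\prod_{\xi^k=1}\ \prod_{\xi'^k=1}\bigl(3d_\delta+3\omega\delta\xi+3\ov{\omega\delta}\xi'\bigr).\]
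It is a Galois invariant algebraic integer, so it lies in $\BZ$. Each factor has absolute value at most $3n+6\sqrt{3n}\leq14n$. By Lemma \ref{roots},
\begin{equation}\label{size}
0<|R_k(\delta)|\leq(14n)^{k^2}\qquad\text{if $\delta$ is not represented.}
\end{equation}

\begin{prop}\label{germain}
Suppose that $(a,b,c)$ has type $\delta$. If $\ell=kp+1$ is a prime with $\ell\equiv1\pmod 3$ and $\ell\nmid c$, then $\ell\mid R_k(\delta)$.
\end{prop}

\begin{proof}
Let $\mathfrak L$ be a prime of $K(\mu_k)$ above $\ell$. Since $\ell$ splits in $K$ and $\ell\nmid c=u\gamma\ov\gamma$, the elements $u,\gamma,\ov\gamma$ reduce modulo $\mathfrak L$ to elements of $\BF_\ell^\times$. So $(\gamma/u)^p$ and $(\ov\gamma/u)^p$ reduce to roots of $T^k-1$, and they are congruent to some $\xi,\xi'\in\mu_k$. By \eqref{three}, the corresponding factor of $R_k(\delta)$ lies in $\mathfrak L$.
\end{proof}

\section{Reduction of the Frey curve at auxiliary primes}

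We now remove the hypothesis $\ell\nmid c$. As in \cite{Kraus}, consider the elliptic curve
\[E:\ y^2=x^3+3abx+b^3-a^3=\prod_{i=0}^2\bigl(x-\omega^ia+\omega^{-i}b\bigr).\]
Its invariants are $c_4=-144ab$ and $\Delta=-432n^2c^{2p}$. So $E$ is semistable outside $6$. At a prime $q\nmid6n$, it has good reduction if $q\nmid c$, and multiplicative reduction with $p\mid v_q(\Delta)$ if $q\mid c$.

The points of order $2$ are defined over $K$. Hence $4$ divides $\#E(\BF_q)$ at every good prime $q\equiv1\pmod 3$, and so
\begin{equation}\label{four}
a_q(E)\in4\BZ\qquad\text{for every good prime }q\equiv7\pmod{12}.
\end{equation}

Let $p>\max(163,n)$. Then $E[p]$ is irreducible by Mazur's theorem \cite{Mazur}. We apply modularity \cite{BCDT} and level lowering \cite{Ribet}; see \cite{Siksek} for the form used here. They give a newform $f$ of weight $2$, trivial character and level dividing $2^83^5n$, and a prime $\mathfrak p\mid p$ of its coefficient field, such that for all primes $q\nmid6np$
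\begin{equation}\label{cong}
a_q(f)\equiv
\begin{cases}
a_q(E)\pmod{\mathfrak p},& q\nmid c,\\
\pm(q+1)\pmod{\mathfrak p},& q\mid c.
\end{cases}
\end{equation}

\begin{prop}\label{good}
There is a constant $p_0(n)$ with the following property. If $p>p_0(n)$ and $\ell$ is a prime such that
\begin{equation}\label{aux}
\ell\equiv7\pmod{12},\qquad \ell\equiv1\pmod p,\qquad \ell<(p-2)^2/4,
\end{equation}
then $\ell\nmid c$.
\end{prop}

\begin{proof}
The form $f$ belongs to a finite set depending only on $n$. Suppose that $a_q(f)\notin4\BZ$ for some prime $q\equiv7\pmod{12}$ with $q\nmid n$, and fix the least such $q$. By \eqref{four}, \eqref{cong} and the Hasse bound, $p$ divides the norm of
\[q\,\bigl(a_q(f)^2-(q+1)^2\bigr)\prod_{t\in4\BZ,\ |t|\leq2\sqrt q}\bigl(a_q(f)-t\bigr).\]
This number depends only on $f$ and $n$. It is nonzero because $a_q(f)\notin4\BZ$ and $|a_q(f)|\leq2\sqrt q<q+1$. Take $p_0(n)$ larger than $163$, $n$ and the absolute values of these finitely many norms.

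For $p>p_0(n)$ it follows that $a_\ell(f)\in4\BZ$. If $\ell\mid c$, then \eqref{cong} gives
\[a_\ell(f)\equiv\pm(\ell+1)\equiv\pm2\pmod p.\]
But $a_\ell(f)\mp2$ is a nonzero integer of absolute value at most $2\sqrt\ell+2<p$, which is a contradiction.
\end{proof}

Together with Proposition \ref{germain}, this gives the following criterion.

\begin{coro}\label{criterion}
Let $p>p_0(n)$, and let $\ell=kp+1$ be a prime satisfying \eqref{aux}. If there is a primitive solution of exponent $p$ and type $\delta$, then $\ell\mid R_k(\delta)$.
\end{coro}

For $n=1$, the represented types are excluded by a theorem of Kraus \cite{Kraus}; see also \cite[Theorem 1]{Freitas}.

\begin{prop}[Kraus]\label{kraus}
If $p\geq17$ and $(a,b,c)$ is a nontrivial solution of $x^3+y^3=z^p$, then $3\mid c$.
\end{prop}

\begin{coro}\label{typeone}
If $n=1$ and $p\geq17$, then the type of a nontrivial solution is not represented.
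\end{coro}

\begin{proof}
We have $a+b\equiv a^3+b^3\equiv0\pmod 3$, so $\sqrt{-3}$ divides $a+b\omega$ and hence divides $\delta$. Thus $d_\delta=1/3$, which is not an integer.
\end{proof}

\begin{remark}
The modular method alone fails for $n=1$ because of the curve of conductor $72$ attached to $2^3+1^3=9$; see \cite{Freitas}. That identity has $\Nm\delta=3$ and $d_\delta=3$, whereas a nontrivial solution has $\Nm\delta=3$ and $d_\delta=1/3$. Lemma \ref{roots} separates the two.
\end{remark}

\section{Existence of auxiliary primes}\label{sec:aux}

This section is independent of the previous ones. Put $\kappa=1/200$.

\begin{thm}\label{supply}
Let $A>0$, and let $P$ be sufficiently large in terms of $A$. For all but at most $P/(\log P)^A$ primes $p\in(P,2P]$, there is a prime $\ell$ with
\[\ell\equiv7\pmod{12},\qquad\ell\equiv1\pmod p,\qquad\ell\leq3P^{1+\kappa}.\]
\end{thm}

Related bounds for the least prime congruent to $1$ modulo almost all integers appear in \cite{Chowla}. We need prime moduli and the extra congruence, so we deduce Theorem \ref{supply} directly from the two estimates below. The deduction applies Chebyshev's identity $\log t=\sum_{d\mid t}\Lambda(d)$ to a sifted sequence.

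\subsection{Two bilinear estimates}

A positive integer is \emph{$y$-rough} if all its prime factors exceed $y$. Put $V(y)=\prod_{q\leq y}(1-1/q)$, where $q$ always denotes a prime. For a large parameter $X$, let
\[L=\log X,\qquad W=\exp(L^{0.24}),\qquad
\alpha(r)=\mathbf 1_{r\text{ prime}}-\frac{\mathbf 1_{r\text{ is $W$-rough}}}{V(W)\log r}.\]
Fix $J\geq1$ and $0.1<\theta_1<\dots<\theta_J<0.2$. Let $\CP_i$ be the set of primes in $[\exp(L^{\theta_i}),\exp(2L^{\theta_i})]$. These sets are disjoint for large $X$, and we write $\CP$ for their union. Let $\nu_i(h)$ be the number of primes of $\CP_i$ dividing $h$, and put
\[V_i=\sum_{q\in\CP_i}\frac1q=\log2+o(1),\qquad
\CW(h)=\prod_{i=1}^J\frac{2^{1-\nu_i(h)}\nu_i(h)}{V_i}.\]
Then $0\leq\CW\leq2^J$ for large $X$. The next proposition is the one-sided marked Type II estimate of \cite[Section 3]{OA}, in the case $q=1/2$, $v=0$, $C=1$ of the notation there.

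\begin{prop}[OpenAI]\label{typeII}
Fix $\vartheta,D>0$, and let $J$ be sufficiently large in terms of $\vartheta$ and $D$. Let $H_1,H_2\geq X^\vartheta$ with $H_1H_2=X$. Suppose that
\begin{itemize}
\item[1.] $F$ is a function on the positive integers with $|F|\leq1$ and $F(qh)=F(h)$ for all $q\in\CP$ and all $h$;
\item[2.] $I\subset[H_1,2H_1]$ is an interval;
\item[3.] $\beta$ is supported on the $W$-rough integers in $[H_2,2H_2]$, and $|\beta|\leq1$.
\end{itemize}
Then
\[\sum_{r\in I}\sum_s\alpha(r)\beta(s)F(rs-1)\CW(rs-1)\ll XL^{-D}.\]
The implied constant and the threshold for $X$ depend only on $\vartheta,D,J$ and the $\theta_i$.
\end{prop}

A sequence $(\eta_k)_{N<k\leq2N}$ satisfies the \emph{Siegel--Walfisz condition} if, for every $B>0$,
\[\sum_{\substack{k\equiv k_0\ (d)\\(k,v)=1}}\eta_k-\frac1{\varphi(d)}\sum_{(k,dv)=1}\eta_k\ll_B\tau(v)N(\log N)^{-B}\]
uniformly for $d,v\geq1$ and $(k_0,d)=1$, with $k$ restricted to any subinterval of $(N,2N]$. The following is a special case of \cite[Corollary 1.1(i)]{FR}. That result allows moduli of size $Q$ whenever $N\leq Q^{-11/12}X^{17/36-\epsilon}$.

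\begin{prop}[Fouvry--Radziwi\l\l]\label{FR}
Let $MN/2\leq X\leq4MN$ and $X^{1/400}\leq N\leq X^{1/200}$. Let $(\lambda_r)_{M<r\leq2M}$ and $(\eta_k)_{N<k\leq2N}$ be bounded sequences, and suppose that the second satisfies the Siegel--Walfisz condition. Then for every $B>0$,
\[\sum_{d\leq X^{101/200}}\Biggl|\sum_{\substack{X<rk\leq2X\\ rk\equiv-1\ (d)}}\lambda_r\eta_k-\frac1{\varphi(d)}\sum_{\substack{X<rk\leq2X\\(rk,d)=1}}\lambda_r\eta_k\Biggr|\ll_B XL^{-B}.\]
\end{prop}

\subsection{Distribution in arithmetic progressions}

From now on $X=P^{1+\kappa}$. Unless stated otherwise, implied constants may depend on $A$, $B$, $J$ and the $\theta_i$.

\begin{lem}\label{weight}
There is a number $w_0=w_0(X)$ with $1\ll w_0\ll1$ such that, for every $B>0$,
\[\sum_{\substack{k\in I,\ k\equiv k_0\ (d)\\(k,v)=1}}\bigl(\CW(k)-w_0\bigr)\ll\tau(v)P^\kappa L^{-B}\]
uniformly for intervals $I\subset[1,P^\kappa]$ and integers $k_0$ and $d,v\geq1$.
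\end{lem}

\begin{proof}
The value $\CW(k)$ depends only on which primes of $\CP$ divide $k$. So $\CW(k)=\sum_{j\mid k}g(j)$, where $g$ is supported on the squarefree products of primes of $\CP$ and $|g(j)|\leq2^J\tau(j)$. Let $w_0=\sum_jg(j)/j$ be the mean value of $\CW$. Then $w_0\leq2^J$. The integers with $\nu_i=1$ for all $i$ contribute at least $\prod_{q\in\CP}(1-1/q)\gg1$ to this mean, so $w_0\gg1$.

By M\"obius inversion we may assume $v=1$. If $d>L^B$, the trivial bound suffices. If $d\leq L^B$, then $d$ has no prime factor in $\CP$. All primes of $\CP$ are at most $\exp(L^{0.2})$, so Rankin's method with exponent $L^{-0.2}$ gives
\[\sum_{j>P^{\kappa/2}}\frac{|g(j)|}j\ll\exp\Bigl(-\frac{\kappa\log P}{2L^{0.2}}\Bigr)\prod_{q\in\CP}\Bigl(1+\frac{2e}q\Bigr)\ll L^{-B}.\]
Therefore
\[\sum_{k\in I,\ k\equiv k_0\ (d)}\CW(k)=\sum_{j\leq P^{\kappa/2}}g(j)\Bigl(\frac{|I|}{dj}+O(1)\Bigr)+O(P^\kappa L^{-B})=\frac{w_0|I|}d+O(P^\kappa L^{-B}).\qedhere\]
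\end{proof}

Let $\CB$ be any set of primes in $(P,2P]$. Put $F(h)=1$ if $h\equiv6\pmod{12}$ and $h$ has a prime factor in $\CB$, and $F(h)=0$ otherwise. The set $\CP$ is disjoint from $\{2,3\}\cup\CB$, so $F$ satisfies the first condition of Proposition \ref{typeII}. Define
\[w(t)=\begin{cases}F(t-1)\CW(t-1),&X<t-1\leq2X,\\0,&\text{otherwise,}\end{cases}
\qquad\qquad\CM=w_0\sum_{p\in\CB}\frac X{12p}.\]
Define the remainders $\varrho_d$ by
\[\sum_{d\mid t}w(t)=\mathbf 1_{(d,6)=1}\frac{\CM}d+\varrho_d,\]
where the sum is over $t$.

\begin{lem}\label{level}
For every $B>0$ we have $\sum_{d\leq X^{101/200}}|\varrho_d|\ll XL^{-B}$, uniformly in $\CB$.
\end{lem}

\begin{proof}
Since $P^2>2X$, each $t$ in the support of $w$ is uniquely of the form $6pk+1$ with $p\in\CB$ and $k$ odd. Then $w(t)=\CW(k)$ and $P^\kappa/12<k\leq P^\kappa/3$. In particular $\varrho_d=0$ if $(d,6)>1$.

The indicator function of the odd integers satisfies the Siegel--Walfisz condition. By Lemma \ref{weight}, so does $\eta_k=\CW(k)\mathbf 1_{k\text{ odd}}$ for $N=P^\kappa/12$ and for $N=P^\kappa/6$. Apply Proposition \ref{FR} with these two values of $N$, with $M=6P$, and with $\lambda$ the indicator function of $\{6p:p\in\CB\}$.

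Let $(d,6)=1$ and $d\leq X^{101/200}$. Then $d<P$, so $d$ is prime to every $p\in\CB$. The two main terms in Proposition \ref{FR} add up to
\[\frac1{\varphi(d)}\sum_{p\in\CB}\ \sum_{\substack{X/6p<k\leq X/3p\\(k,2d)=1}}\CW(k)
=\frac1{\varphi(d)}\sum_{p\in\CB}\Bigl(w_0\frac X{6p}\cdot\frac{\varphi(d)}{2d}+O\bigl(\tau(d)P^\kappa L^{-B-2}\bigr)\Bigr),\]
by Lemma \ref{weight}. This equals $\CM/d+O\bigl(XL^{-B-2}\tau(d)/\varphi(d)\bigr)$. The lemma follows because $\sum_{d\leq X}\tau(d)/\varphi(d)\ll L^2$.
\end{proof}

For $3\leq y\leq X^{1/400}$ and a $y$-rough integer $s\geq1$, let
\[S(s,y)=\sum_{\substack{t\equiv0\ (s)\\ t\text{ is $y$-rough}}}w(t).\]
We apply the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} with level $X^{1/400}$. Since $\prod_{3<q\leq y}(1-1/q)=3V(y)$, it gives
\begin{equation}\label{FL}
S(s,y)=\frac{3V(y)\CM}s\Bigl(1+O\bigl(e^{-L/(400\log y)}\bigr)\Bigr)+O\Bigl(\sum_d|\varrho_{ds}|\Bigr)
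\end{equation}
with \emph{absolute} implied constants. Here $d\leq X^{1/400}$ runs over squarefree products of primes at most $y$. The product $ds$ determines $d$ and $s$. So by Lemma \ref{level}, the last term of \eqref{FL}, summed over all $y$-rough $s\leq3\sqrt X$, is $O(XL^{-B})$ for every $B$.

\subsection{Detecting primes}

Let $\varpi$ be Buchstab's function, so that $u\varpi(u)=1$ for $1\leq u\leq2$ and $(u\varpi(u))'=\varpi(u-1)$ for $u>2$. Let $\gamma_0$ be Euler's constant. We use two classical facts \cite[Chapter III.6]{Tenenbaum}. First, $u(\varpi(u)-e^{-\gamma_0})\to0$ as $u\to\infty$. Second, for $T\geq y\geq2$ the number of $y$-rough integers up to $T$ is
\[\frac{T\varpi(\log T/\log y)-y}{\log y}+O\Bigl(\frac T{(\log y)^2}\Bigr).\]
For fixed $U\geq200$ put $Z=X^{1/(2U)}$. Partial summation then gives
\begin{equation}\label{buchstab}
\sum_{\substack{1<s\leq3\sqrt X\\ s\text{ is $Z$-rough}}}\frac1s=\int_1^U\varpi(u)\,du+o(1)=(U+1)\varpi(U+1)-1+o(1).
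\end{equation}

\begin{proof}[Proof of Theorem \ref{supply}]
Let $U\geq200$ be an absolute constant, to be specified at the end. Put $\vartheta=1/(4U)$ and $D=2A+6$, and fix $J$ and the $\theta_i$ as in Proposition \ref{typeII}.

Let $\CB$ be the set of primes $p\in(P,2P]$ for which there is no prime $\ell$ as in the theorem. Suppose that $\#\CB>P/(\log P)^A$. Then $\CM\gg XL^{-A}$, so any error $O(XL^{-A-1})$ is $o(\CM)$. If $\ell$ is a prime with $w(\ell)\neq0$, then $\ell\equiv7\pmod{12}$, $\ell\leq3X$, and $\ell\equiv1\pmod p$ for some $p\in\CB$. This is impossible, so $w$ vanishes on the primes.

Sum the identity $\log t=\sum_{d\mid t}\Lambda(d)$ with weight $w(t)$ over the $Z$-rough integers $t$. Those which are not squarefree contribute $O(XL/Z)$. Separating the prime factors $q\leq\sqrt X$ from the others, and using that $t$ is composite, we obtain
\begin{equation}\label{cheb}
L\,S(1,Z)\leq T_1+T_2+o(\CM),
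\end{equation}
where
\[T_1=\sum_{Z<q\leq\sqrt X}S(q,Z)\log q,\qquad
T_2=\sum_{q>\sqrt X}\ \sum_{\substack{s>1\\ s\text{ is $Z$-rough}}}w(qs)\log q.\]
By Mertens' theorems, $LV(Z)=2Ue^{-\gamma_0}+o(1)$ and
\[\sum_{Z<q\leq\sqrt X}\frac{\log q}q=\Bigl(\frac12-\frac1{2U}\Bigr)L+O(1).\]
So \eqref{FL} with $y=Z$ gives
\begin{equation}\label{T1}
L\,S(1,Z)-T_1=3\CM\Bigl((U+1)e^{-\gamma_0}+O\bigl(Ue^{-U/200}\bigr)+o(1)\Bigr),
\end{equation}
and the implied constant here is absolute.

Next we replace the prime $q$ in $T_2$ by a $W$-rough integer. Put
\[T_2'=\frac1{V(W)}\sum_{\substack{r>\sqrt X\\ r\text{ is $W$-rough}}}\ \sum_{\substack{s>1\\ s\text{ is $Z$-rough}}}w(rs),\]
so that
\[T_2-T_2'=\sum_{r>\sqrt X}\ \sum_{\substack{s>1\\ s\text{ is $Z$-rough}}}\alpha(r)\,w(rs)\log r.\]
In this sum $r\leq3X/Z$ and $|\alpha(r)|\leq1$. Let $\epsilon=L^{-A-3}$. Cover the range of $r$ by $O(L/\epsilon)$ disjoint intervals $(H,(1+\epsilon)H]$ with $\sqrt X\leq H\leq3X/Z$. On each of them we make two changes.
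\begin{itemize}
\item[1.] We replace $\log r$ by $\log H$. There are $O(XL)$ pairs $(r,s)$ in all, so this costs $O(\epsilon XL)$.
\item[2.] We replace the condition $X<rs-1\leq2X$ by $X/H<s\leq2X/H$. For each $r$ this affects $O(\epsilon X/r+1)$ values of $s$, so it costs $O(\epsilon XL^2+XL/Z)$ in all.
\end{itemize}
Each resulting sum is $\log H$ times a sum as in Proposition \ref{typeII}. Indeed $H_1=H\geq\sqrt X$ and $H_2=X/H\geq Z/3\geq X^\vartheta$, and $Z$-rough integers are $W$-rough. Hence
\[T_2-T_2'\ll\epsilon XL^2+XL/Z+\epsilon^{-1}XL^{2-D}\ll XL^{-A-1}.\]

In $T_2'$ we have $s\leq3\sqrt X$. Since $w\geq0$, we may keep this bound and drop the condition $r>\sqrt X$. By \eqref{FL} with $y=W$ and by \eqref{buchstab},
\begin{equation}\label{T2}
T_2'\leq\frac1{V(W)}\sum_{\substack{1<s\leq3\sqrt X\\ s\text{ is $Z$-rough}}}S(s,W)=3\CM\bigl((U+1)\varpi(U+1)-1+o(1)\bigr).
\end{equation}
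Combining \eqref{cheb}, \eqref{T1} and \eqref{T2}, and dividing by $3\CM$, we find
\[1\leq(U+1)\bigl(\varpi(U+1)-e^{-\gamma_0}\bigr)+O\bigl(Ue^{-U/200}\bigr)+o(1).\]
The implied constant is absolute. So $U$ can be chosen at the outset so that the first two terms on the right add up to at most $1/2$. For large $P$ this is a contradiction.
\end{proof}

\section{The exceptional exponents}

\begin{thm}\label{count}
Let $n\geq1$ and $A>0$. The number of primes $5\leq p\leq Y$ for which $x^3+y^3=nz^p$ has a primitive solution whose type is not represented is $O_{n,A}(Y/(\log Y)^A)$.
\end{thm}

\begin{proof}
It suffices to count these primes in $(P,2P]$ for large $P$. Discard the primes excluded in Theorem \ref{supply}. For each remaining $p$ there is a prime $\ell=kp+1\equiv7\pmod{12}$ with $k\leq3P^\kappa$, and it satisfies \eqref{aux}. By Corollary \ref{criterion}, $\ell$ divides $R_k(\delta)$ for some $\delta\in\Types_n$ which is not represented.

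By \eqref{size}, such an $R_k(\delta)$ has $O_n(k^2)$ prime factors. The pair $(k,\ell)$ determines $p$. So the number of remaining primes $p$ is
\[\ll_n\sum_{k\leq3P^\kappa}k^2\ll P^{3\kappa}.\]
Adding the at most $P/(\log P)^A$ discarded primes gives the result.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Let $\mathcal E$ be the set of exponents counted in either theorem. In Theorem \ref{main2}, no element of $\Types_n$ is represented. In Theorem \ref{main}, a nontrivial solution of prime exponent $p\geq17$ has a type which is not represented, by Corollary \ref{typeone}. In both cases Theorem \ref{count} gives
\[\#\{p\leq T:\ p\in\mathcal E,\ p\text{ prime}\}\ll T/(\log T)^{2A+1}\qquad(T\geq2).\]

Put $y=\exp(\sqrt{\log Y})$. The number of integers $m\leq Y$ with no prime factor above $y$ is $O\bigl(Y\exp(-\tfrac12\sqrt{\log Y})\bigr)$ by \cite[Chapter III.5]{Tenenbaum}. Suppose that $m\in\mathcal E$ has a prime factor $p>y$. A solution $(a,b,c)$ of exponent $m$ gives the solution $(a,b,c^{m/p})$ of exponent $p$, so $p\in\mathcal E$. By partial summation, the number of such $m\leq Y$ is at most
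\[Y\sum_{\substack{p\in\mathcal E\text{ prime}\\ p>y}}\frac1p\ll\frac Y{(\log y)^{2A}}=\frac Y{(\log Y)^A}.\]
This proves both bounds. Taking $A=2$ gives the density statement in Theorem \ref{main}.
\end{proof}

\end{document}
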